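\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\title{Polynomial-Time Approximation of Long-Range Quantum Spin Chains in the Tensor-Train Format}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Thermal states of quantum spin chains whose interactions decay like $r^{-\alpha}$, $\alpha>2$, are known to have Tensor-Train approximations of polynomial rank. Computing such an approximation in polynomial time was left as an open problem (Kim et al., arXiv:2509.12014). In this paper, the problem is solved. For $d$ sites and inverse temperature $\beta$, the partition function and the Gibbs state are computed to accuracy $\eps$ in $e^{O(\beta)}(d/\eps)^{O(1)}$ operations. For two-body interactions, the cost remains polynomial at every fixed temperature when $\alpha=2$, where phase transitions occur. This threshold is sharp: for every $\alpha<2$ the problem is NP-hard at low temperature. For random couplings, polynomial cost is obtained for all $\alpha>3/2$. The proofs rest on the singular spectrum of the subdiagonal blocks of the coupling matrix. Finally, gapped ground states are computed in polynomial time for $\alpha>2$, which answers a question of Kuwahara and Saito.
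\end{abstract}

\section{Introduction}

Interactions that decay like a power $r^{-\alpha}$ of the distance occur in chains of trapped ions, Rydberg atoms and polar molecules. The equilibrium properties of such a chain are encoded in the partition function $Z=\Tr e^{-\beta H}$ and the Gibbs state $e^{-\beta H}/Z$. Both involve matrices whose size is exponential in the number $d$ of sites. For classical chains, Markov chain methods are efficient when the interaction across each cut is small \cite{BKMP}. For quantum chains, sampling is in general obstructed by the sign problem. The standard tool is instead the Tensor-Train (TT) format \cite{Os}, known in physics as the matrix product format.

For interactions of finite range, this approach is well understood. Gibbs states can be approximated in polynomial time at every fixed temperature \cite{Ha,MSVC,KAA}, and so can unique gapped ground states \cite{LVV}.

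Less is known for power laws. At high temperature, cluster expansions give polynomial-time algorithms for the partition function \cite{PZC,SA}. At arbitrary temperature, Achutha, Kim, Kimura and Kuwahara \cite{AKKK} gave a quasi-polynomial algorithm. Kim et al.\ \cite{Kim} then proved that approximations of rank $(d/\eps)^{O(\beta)}$ exist for $\alpha>2$, and stated their efficient construction as an open problem. Transfer operators for long-range chains are the subject of the recent preprint \cite{TO}, with which we have not been able to make a detailed comparison. For gapped ground states and $\alpha>2$, Kuwahara and Saito \cite{KS} proved an area law and asked for an algorithm with a guaranteed running time, which they expected to be quasi-polynomial. The rank bounds of \cite{Kim} place that problem in NP.

Our starting point is an idea of Rohrbach, Dolgov, Grasedyck and Scheichl \cite{RDGS}, who bounded the TT ranks of Gaussian densities. They treat one cut at a time, diagonalize the coupling across it by a singular value decomposition (SVD), and replace the exponential of the coupling by a polynomial in the singular coordinates. We apply this idea to the Dyson expansion of $e^{-\beta H}$.

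In this paper, we obtain deterministic polynomial-time algorithms at every temperature for $\alpha>2$ (Theorem~\ref{thm:sum}) and, for two-body interactions, for $\alpha=2$ (Theorem~\ref{thm:svd}). The second case includes the inverse-square Ising chain, which has a phase transition \cite{FS}, together with arbitrary bounded transverse fields. No decay of correlations is used. Theorem~\ref{thm:hard} shows that the exponent $2$ cannot be lowered, and Theorem~\ref{thm:gs} settles the question on ground states.

Two obstacles are absent in the Gaussian case. First, the operators do not commute, so every singular coordinate carries a continuous time variable. We prove a mixed smoothness estimate in these variables and then truncate as in sparse grid and sparse polynomial approximation \cite{BG,CDS}. Second, a rank bound is not an algorithm, because truncating site by site may amplify errors exponentially. We determine all sites at once from one least-squares problem. This is similar in spirit to Moitra's use of a linear program in place of a recursion \cite{Mo}.

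The paper has the following structure. Section~\ref{sec:pre} fixes notation. Section~\ref{sec:main} contains the main theorems and their proofs, and Section~\ref{sec:sharp} examines exponents below $2$. Ground states are treated in Section~\ref{sec:gs}, and Section~\ref{sec:end} concludes.

\section{Spin Chains and Tensor Decompositions}\label{sec:pre}

Let $\M=\C^{n\times n}$. Operators on a chain of $d\ge2$ sites are elements of $\M^{\otimes d}$. We write $\Tr$ for the trace, $\tr$ for the trace normalized by $\tr I=1$, $\|X\|$ for the operator norm and $\|X\|_2=(\tr X^*X)^{1/2}$. Fix an orthonormal basis $W_0=I,W_1,\dots,W_{n^2-1}$ of $\M$ consisting of unitaries, such as the Pauli or the clock-and-shift matrices. A \emph{string} is a tensor product $P$ of these matrices. Its support is the set of sites where the factor is not $I$, and $P\ni i$ means that $i$ lies in the support.

Throughout, $H=\sum_PJ_PP$ is Hermitian, the sum runs over strings whose support has between $1$ and $q$ sites, and for some $\kappa\ge1$
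\begin{equation}\label{eq:loc}
\sum_{P\ni i}|J_P|\le\kappa\qquad\text{for all }i.
\end{equation}

\begin{definition}
$H$ has \emph{decay exponent} $\alpha$ if $\sum_{P\ni i,j}|J_P|\le\kappa|i-j|^{-\alpha}$ for all $i\ne j$.
\end{definition}

Up to the value of $\kappa$, this is the condition used in \cite{Kim}. Cutting the chain after site $k$ gives
\begin{equation}
H=H_{\le k}+H_{>k}+V_k,\qquad V_k=\sum_{P,Q\ne I}A_k(Q,P)\,P\otimes Q,\qquad A_k(Q,P):=J_{P\otimes Q}.
\end{equation}
Here $P$ is a \emph{left} string on the sites $\le k$ and $Q$ is a \emph{right} string on the sites $>k$. We call $A_k$ the $k$-th \emph{subdiagonal block}.

An operator is in the TT format with ranks $r_k$ if it is given as
\[
\sum_{a_1,\dots,a_d}G_1(a_1)\cdots G_d(a_d)\;W_{a_1}\otimes\dots\otimes W_{a_d},\qquad G_k(a)\in\C^{r_{k-1}\times r_k},\quad r_0=r_d=1.
\]
Vectors are treated in the same way. The core $G_k$ is \emph{left-orthonormal} if $\sum_aG_k(a)^*G_k(a)=I$. The $k$-th \emph{matricization} is the coefficient matrix with row index $(a_1,\dots,a_k)$. Sums, products, inner products and the truncated SVD of a matricization can be computed at a cost polynomial in $d$ and the ranks \cite{Os}.

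We also need notation for Dyson series. Fix an integer $b\ge1$. A \emph{word} over a set of strings is a sequence $x=((\tau_1,Q_1),\dots,(\tau_m,Q_m))$ with $0<\tau_1<\dots<\tau_m<b$ and length $|x|=m\ge0$. The integral $\int dx$ sums over $m$ and the strings and integrates over the times. For a function $u$ on strings we put $u(x)=\prod_lu(Q_l)$, so that $\int u(x)\,dx=\exp(b\sum_Qu(Q))$. For Hermitian $K$, let
\[
E_K(x)=e^{-\tau_1K}Q_1e^{-(\tau_2-\tau_1)K}\cdots Q_me^{-(b-\tau_m)K}.
\]
The Dyson series then reads $\exp(-bK+b\sum_Qu(Q)Q)=\int u(x)E_K(x)\,dx$.

\begin{lemma}\label{lem:holder}
We have $\|E_K(x)\|_2\le\|e^{-bK}\|_2$. If the exponentials in $E_K(x)$ are replaced by ordered exponentials of $-K-B(\tau)$, with $B(\tau)$ not necessarily Hermitian, the bound is multiplied by $\exp\int_0^b\|B(\tau)\|\,d\tau$.
\end{lemma}
\begin{proof}
Apply H\"older's inequality with the Schatten exponent $2b/t$ for a factor $e^{-tK}$ and the operator norm for all other factors. For the second claim, expand in $B$ first.
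\end{proof}

\subsection{The Computational Problem}

Given the coefficients $J_P$, $\beta>0$ and $0<\eps<1$, the \emph{thermal problem} is to compute a number $\hat Z$ and a density matrix $\hat\rho$ in the TT format with
\[
|\hat Z/Z-1|\le\eps,\qquad\Tr|\hat\rho-e^{-\beta H}/Z|\le\eps.
\]
We count arithmetic operations, and we charge polynomial cost for the SVD or the exponential of an explicitly given matrix. Floating-point errors are not analyzed. The letter $c$ denotes constants that depend only on $n$, $q$, $\kappa$ and the exponents $\alpha,\theta,p$ in the hypotheses. In particular, $c$ does not depend on $d$, $\beta$, $\eps$ or the parameter $L\ge1$ below.

\section{Bounds on Ranks and Computational Cost}\label{sec:main}

We give two conditions on the subdiagonal blocks under which the thermal problem can be solved efficiently. The first concerns their entries.

\begin{theorem}\label{thm:sum}
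Let $0<\theta<1$, and suppose that for all $i$ and $k$
\[
\sum_{P\ni i}|J_P|^\theta\le\kappa,\qquad\sum_{P,Q}|A_k(Q,P)|^\theta\le L.
\]
Then the thermal problem can be solved deterministically in
\begin{equation}\label{eq:cost}
e^{c(1+\beta)L}(d/\eps)^c
\end{equation}
operations. In particular, the cost is $e^{c\beta}(d/\eps)^c$ for every decay exponent $\alpha>2$.
\end{theorem}

The cost also bounds the ranks of the output. For $\alpha>2$, the theorem therefore improves the existence bound $(d/\eps)^{O(\beta)}$ of \cite{Kim}, and the algorithm stays polynomial up to $\beta=O(\log d)$.

At $\alpha=2$, the second sum can grow like a power of $d$ for every $\theta<1$. Selecting large entries is then not enough, and we use the singular values.

\begin{theorem}\label{thm:svd}
Let $q=2$. Let $w:\mathbb N\to(0,1]$ be a given non-increasing function with $\sum_{x\le d}w(x)\le L$, such that $|J_P|\le\kappa w(j-i)$ whenever $P$ has support $\{i,j\}$, $i<j$. For $P$ at site $i\le k$ and $Q$ at site $j>k$, put
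\[
\tilde A_k(Q,P)=\frac{A_k(Q,P)}{\sqrt{w(j-k)\,w(k+1-i)}}.
\]
Suppose that, for some $p>0$, the singular values of every $\tilde A_k$ satisfy $\sigma_1\le\kappa$ and $\sum_j\sigma_j^p\le\kappa L$. Then the thermal problem can be solved deterministically at the cost \eqref{eq:cost}. In particular, the cost is $d^{c(1+\beta)}\eps^{-c}$ for decay exponent $\alpha=2$.
\end{theorem}

Neither theorem requires translation invariance or any condition on signs. Many-body terms of bounded range can be added to the case $\alpha=2$ by grouping neighbouring sites.

\subsection{Proofs of the Theorems}

Let $b=\lceil\beta/2\rceil$. Multiplying $H$ by $\beta/(2b)\le1$ preserves the hypotheses, so we assume $\beta=2b$. Put
\[
\psi=e^{-bH},\qquad z=\|\psi\|_2,\qquad z_k=\|e^{-bH_{\le k}}\|_2,\qquad z_k'=\|e^{-bH_{>k}}\|_2 .
\]
Then $Z=n^dz^2$. We first write $\psi$ as an exact tensor train whose bond spaces are spaces of functions of words. We then find small subspaces of these bond spaces, and finally show how to compute with them.

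Both theorems will be reduced to the following situation. For each cut $1\le k<d$ we are given sets $\mathcal P_k$ and $\mathcal Q_k$ of left and right strings with between $1$ and $q$ sites, such that $A_k$ vanishes outside $\mathcal Q_k\times\mathcal P_k$. They carry positive weights $\nu_k$ and $\mu_k$, respectively, which are extended by zero. We set $\mathcal Q_0=\mathcal Q_d=\emptyset$. For a string $Q$ on the sites $\ge k$, let $u_k(Q)=-J_Q$ if $Q\ni k$, and $u_k(Q)=0$ otherwise. We assume:
\begin{itemize}
\item[(W1)] $\sum_Q\mu_k(Q)\le\kappa L$, $\ \sum_P\nu_k(P)\le\kappa L$, and $\sum_{P\ni i}\nu_k(P)\le\kappa$ for all $i$.
\item[(W2)] The singular values of $\tilde A_k(Q,P)=A_k(Q,P)/\sqrt{\mu_k(Q)\nu_k(P)}$ satisfy $\sigma_1\le\kappa$ and $\sum_j\sigma_j^p\le\kappa L$.
\item[(W3)] For $1\le k\le d$ and every string $Q$ on the sites $>k$, the sum $\sum_a(\mu_{k-1}+|u_k|)(W_a\otimes Q)$ is at most $\kappa\mu_k(Q)$ if $Q\neq I$, and at most $\kappa$ if $Q=I$.
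\end{itemize}
These conditions pass to each subchain Hamiltonian $H_{\le j}$ by restricting the weights.

For a unit vector $\xi$ we have
$\langle\xi,V_k\xi\rangle=\sum\tilde A_k(Q,P)\langle\sqrt{\mu_k(Q)}\,Q^*\xi,\sqrt{\nu_k(P)}\,P\xi\rangle$,
so $\|V_k\|\le\kappa^2L$. Comparing eigenvalues, and using \eqref{eq:loc} for the second estimate, we get
\begin{equation}\label{eq:z}
z_kz_k'\le e^{cbL}z,\qquad e^{-b\kappa}\le z_k/z_{k-1}\le e^{b\kappa}.
\end{equation}

Let $\F_k$ be the Hilbert space of functions of words over $\mathcal Q_k$ with the first of the two norms
\[
\|\phi\|^2=\int\frac{|\phi(x)|^2}{\mu_k(x)}\,dx,\qquad\|\phi\|_+^2=\int\kappa^{|x|}\frac{|\phi(x)|^2}{\mu_k(x)}\,dx .
\]
Thus $\F_0=\F_d=\C$. For operator-valued functions, $|\phi(x)|$ is replaced by $\|\phi(x)\|_2$. By (W1) and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:l1}
\int|\phi(x)|\,dx\le e^{cbL}\|\phi\|.
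\end{equation}
Expanding $\psi$ in $V_k$ gives
\begin{equation}\label{eq:fact}
\psi=(I\otimes R_k)\Phi_k,
\end{equation}
where
\[
\Phi_k(x)=\sum_{P_1,\dots,P_m}\prod_{l=1}^m\bigl(-A_k(Q_l,P_l)\bigr)\,E_{H_{\le k}}\bigl((\tau_l,P_l)_l\bigr),\qquad R_k\phi=\int\phi(x)E_{H_{>k}}(x)\,dx .
\]
In particular, $\Phi_0=1$ and $\Phi_d=\psi$.

We now define the cores. Let $y$ be a word over $\mathcal Q_{k-1}$ and $y'$ a word over the support of $u_k$, and merge them in time order. Let $U(y,y')\in\M$ be the ordered product of the factors at site $k$, which is unitary. Let $x(y,y')$ be the word that remains after removing site $k$ from all strings and dropping the letters that become $I$. By (W3), it is a word over $\mathcal Q_k$. For $\phi\in\F_{k-1}$, define the $\M$-valued function $\T_k\phi$ by
\[
\int f(x)\,(\T_k\phi)(x)\,dx=\iint f(x(y,y'))\,\phi(y)\,u_k(y')\,U(y,y')\,dy\,dy'\qquad\text{for all bounded }f.
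\]

\begin{lemma}\label{lem:core}
We have $\Phi_k=(I\otimes\T_k)\Phi_{k-1}$, $\ R_{k-1}=(I\otimes R_k)\T_k$, and $\|\T_k\phi\|\le e^{cb}\|\phi\|_+$.
\end{lemma}
\begin{proof}
Expand the exponentials in $\Phi_k$ as well. Then $\Phi_k(x)$ is an integral over the words of terms of $H$ whose supports begin at or before $k$ and whose restriction to the sites $>k$ is $x$. The integrand is $\prod(-J_P)$ times the ordered product of the restrictions to the sites $\le k$. Separating the terms that begin at $k$ gives the first identity. The second identity is the Dyson series of $H_{>k-1}=H_{>k}-\sum u_k(Q)Q$ around $H_{>k}$. All these series converge absolutely.

A pair $(y,y')$ with $x(y,y')=x$ is specified by a word of dropped letters and by choosing, for every letter, its factor at site $k$ and whether it belongs to $y$ or $y'$. Write $\int_x$ for integration over these data, and let $g(y,y')=(\mu_{k-1}/\kappa)(y)\,(|u_k|/\kappa)(y')$. By (W3), $\int_xg\le e^b\mu_k(x)$. Hence
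\[
\|(\T_k\phi)(x)\|_2^2\le e^b\mu_k(x)\int_x\frac{|\phi(y)|^2|u_k(y')|^2}{g(y,y')}.
\]
Dividing by $\mu_k(x)$ and integrating gives $\|\T_k\phi\|^2\le e^b\|\phi\|_+^2\int(\kappa|u_k|)(y')\,dy'\le e^{b(1+\kappa^2)}\|\phi\|_+^2$.
\end{proof}

Next we quantify the smoothness of $\Phi_k$ in the time variables. Let $\E_\ell$ average a function on $[0,b)$ over dyadic intervals of length $2^{-\ell}$. The projections onto the levels of the Haar basis are $D_0=\E_0$ and $D_\ell=\E_\ell-\E_{\ell-1}$. For left strings $P_1,\dots,P_m$ and $\tau\in[0,b)^m$, let $M(\tau)$ be $E_{H_{\le k}}$ evaluated at the word obtained by sorting the letters $(\tau_l,P_l)$. This function jumps when two non-commuting strings pass each other.

\begin{lemma}\label{lem:reg}
Fix $P_1,\dots,P_m\in\mathcal P_k$ and a cube $\prod_l[s_l,s_l+1)$ with integers $0\le s_l<b$. Let $N_l$ be the number of indices $l'$, including $l$, such that $s_{l'}=s_l$ and the supports of $P_l$ and $P_{l'}$ meet. Then for all levels $\ell_1,\dots,\ell_m\ge0$,
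\[
\|(D_{\ell_1}\otimes\dots\otimes D_{\ell_m})M\|^2_{L^2(\mathrm{cube})}\le z_k^2\prod_{l=1}^mc\,N_l^{1/(2q)}\,2^{-\ell_l/(4q)}.
\]
\end{lemma}
\begin{proof}
Put $\delta_l=2^{-\ell_l}$ and $\mathcal I=\{l:\ell_l\ge1\}$. For $l\in\mathcal I$, let $\tau_l'$ be $\tau_l$ with its $\ell_l$-th binary digit after the point flipped. Otherwise let $\tau_l'=\tau_l$. Let $\tilde M(\tau)$ be the result of applying $f\mapsto\frac12(f(\tau_l)-f(\tau_l'))$ to $M$ in every variable $l\in\mathcal I$. The function to be estimated is $(\bigotimes_l\E_{\ell_l})\tilde M$, so it suffices to bound $\tilde M$.

Fix $\tau$, and let $T_l$ be the closed interval with endpoints $\tau_l,\tau_l'$. Call $l\in\mathcal I$ \emph{free} if $T_l$ contains neither $\tau_{l'}$ nor $\tau'_{l'}$ for any $l'\ne l$ such that $P_{l'}$ meets $P_l$. Introduce a complex variable $t_l$ for each free $l$, and replace $H_{\le k}$ at time $s$ by
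\[
K_t(s)=\sum_PJ_PP\prod_{l\text{ free}:\ s\in T_l,\ P\text{ meets }P_l}t_l,
\]
where the sum is over the terms of $H_{\le k}$. This defines an entire function $\tilde M(\tau;t)$ that equals $\tilde M(\tau)$ at $t=(1,\dots,1)$. If $t_l=0$, then $P_l$ commutes with everything that acts during $T_l$. It can be moved from one end of $T_l$ to the other, so $\tilde M(\tau;t)=0$.

If two intervals intersect, one contains an endpoint of the other. Free indices with a common point $s\in T_l$ therefore have disjoint supports, and each product in $K_t(s)$ has at most $q$ factors. On the polydisc $|t_l|\le\delta_l^{-1/q}$, such a product differs from $1$ by at most $2\sum\delta_l^{-1}$, summed over its factors. With \eqref{eq:loc} this gives $\int\|K_t(s)-H_{\le k}\|\,ds\le2q\kappa m$. Lemma~\ref{lem:holder} and the Schwarz lemma in each variable yield
\begin{equation}\label{eq:schwarz}
\|\tilde M(\tau)\|_2\le z_ke^{2q\kappa m}\prod_{l\text{ free}}\delta_l^{1/q}.
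\end{equation}

Now let $\tau$ be uniform on the cube, and let $\pi_S$ be the probability that no element of $S\subseteq\mathcal I$ is free. In this event each $l\in S$ has a witness $f(l)\ne l$, one of at most $N_l$ candidates, such that $\tau_l$ is within $\delta_l$ of $\tau_{f(l)}$ or $\tau'_{f(l)}$. Given $\tau_{f(l)}$, this has probability at most $4\delta_l$. Fix the map $f$, and in each of its cycles drop the condition for one index with the largest $\delta_l$. The remaining conditions form a forest and can be integrated starting from the leaves. Every cycle has at least two elements, so their probability is at most $\prod_{l\in S}4\delta_l^{1/2}$. Summing over $f$ and using $\pi_S\le1$, we obtain
\[
\pi_S\le\pi_S^{1/(2q)}\le\prod_{l\in S}(4N_l)^{1/(2q)}\delta_l^{1/(4q)}.
\]
By \eqref{eq:schwarz}, $\E\|\tilde M\|_2^2\le z_k^2c^m\sum_{S\subseteq\mathcal I}\pi_S\prod_{l\in\mathcal I\setminus S}\delta_l^{2/q}$, and the claim follows.
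\end{proof}

The loss $N_l$ counts only strings that overlap $P_l$. This is what keeps the exponent in the next lemma linear in $L$, as required for $\alpha=2$.

We identify functions of words of length $m$ with symmetric functions of $m$ unordered letters. Let $v_j$ be a complete orthonormal set of left singular vectors of $\tilde A_k$, allowing $\sigma_j=0$. For a Haar function $h$ of level $\ell$, define
\[
e_{j,h}(\tau,Q)=\sqrt{\mu_k(Q)}\,v_j(Q)\,h(\tau),\qquad\omega_{j,h}=\frac{\sigma_j}{2\kappa}\,2^{-\ell/(16q)}\le\frac12 .
\]
The symmetrized products of the $e_{j,h}$, indexed by finite multisets of pairs $(j,h)$, form a basis of $\F_k$ that is orthogonal for both norms. For $0<\eta<1$, let $\mathcal X_k$ be the span of the products with $\prod\omega_{j,h}\ge\eta$, and let $\Pi_k$ be the orthogonal projection onto it. These products play the role of the polynomials in \cite{RDGS}. We set $\mathcal X_0=\mathcal X_d=\C$.

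\begin{lemma}\label{lem:trial}
We have $\dim\mathcal X_k\le e^{cbL}\eta^{-c}$, and
\[
\|\Phi_k\|_+\le e^{cbL}z_k,\qquad\|\Phi_k-\Pi_k\Phi_k\|_+\le\eta\,e^{cbL}z_k.
\]
Consequently, for $0<\delta<1$, each matricization of $\psi$ is within $\delta z$ of a matrix of rank at most $e^{cbL}\delta^{-c}$ in the Frobenius norm.
\end{lemma}
\begin{proof}
Let $p'=\max(p,32q)$. There are at most $b2^\ell$ Haar functions of level $\ell$, so (W2) gives $\sum\omega_{j,h}^{p'}\le cbL$. The number of retained multisets is thus at most $\eta^{-p'}\prod_{j,h}(1-\omega_{j,h}^{p'})^{-1}\le\eta^{-p'}e^{cbL}$.

On words of length $m$ we have $\Phi_k/\sqrt{\mu_k}=(-\tilde A_k)^{\otimes m}(\sqrt{\nu_k}\,M)$. Up to sign, the coefficient of $\Phi_k$ along $\bigotimes_le_{j_l,h_l}$ is therefore the coefficient of $\sqrt{\nu_k}M$ along the corresponding right singular vectors and Haar functions, multiplied by
\[
\prod_l\sigma_{j_l}=(2\kappa)^m\prod_l\omega_{j_l,h_l}2^{\ell_l/(16q)}.
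\]
The product of the $\omega$'s is always at most $1$, and it is less than $\eta$ for discarded multisets. We apply Lemma~\ref{lem:reg} and sum the series $\sum_\ell2^{\ell/(8q)-\ell/(4q)}$ in each variable. This bounds both $\|\Phi_k\|_+^2$ and $\eta^{-2}\|\Phi_k-\Pi_k\Phi_k\|_+^2$ by $z_k^2\Sigma$, where
\[
\Sigma=\sum_{m\ge0}\frac{c^m}{m!}\sum_{(P_l,s_l)_{l\le m}}\ \prod_{l=1}^m\nu_k(P_l)N_l^{1/(2q)}.
\]

Let $m_{i,s}$ be the number of $l$ with $P_l\ni i$ and $s_l=s$. Then $N_l\le q\prod_{i:P_l\ni i}m_{i,s_l}$, and so $\prod_lN_l\le q^m\prod_{i,s}m_{i,s}^{m_{i,s}}$, with $0^0=1$. Regard the multiplicities of the pairs $(P,s)$ as independent Poisson variables with means $c\nu_k(P)$. Finner's inequality \cite{Fi} states that $\E\prod f_a\le\prod(\E f_a^q)^{1/q}$ for non-negative functions of independent variables, provided each variable enters at most $q$ of the functions. Hence
\[
\Sigma\le e^{cbL}\,\E\prod_{i,s}m_{i,s}^{m_{i,s}/(2q)}\le e^{cbL}\prod_{i,s}\bigl(\E\,m_{i,s}^{m_{i,s}/2}\bigr)^{1/q}.
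\]
Here $m_{i,s}$ is Poisson with mean $\lambda_i=c\sum_{P\ni i}\nu_k(P)$, which is bounded by (W1). Each expectation is thus at most $1+\sum_{m\ge1}\lambda_i^mm^{m/2}/m!\le1+c\lambda_i$. Since $\sum_{i,s}\lambda_i\le cbL$, we get $\Sigma\le e^{cbL}$.

Finally, $\|R_k\|\le e^{cbL}z_k'$ by Lemma~\ref{lem:holder} and \eqref{eq:l1}. Insert $\Pi_k$ into \eqref{eq:fact}, use \eqref{eq:z}, and take $\eta=\delta e^{-cbL}$.
\end{proof}

We turn to the algorithm. A \emph{test form} of rank $r$ consists of bilinear maps $F_i:\M\times\M\to\C^{r_{i-1}\times r_i}$ with $r_0=r_d=1$ and $r_i\le r$. The products $F_1\cdots F_k$ and $F_{k+1}\cdots F_d$ extend to bilinear maps $F_{\le k}$ and $F_{>k}$ on the operators of the two subchains. We require that all $F_i(A,B)$, $F_{\le k}(A,B)$ and $F_{>k}(A,B)$ have spectral norm at most $\|A\|_2\|B\|_2$. For example, $F_i(A,B)=\tr AB$ is a test form with $F_{\le d}(\psi,\psi)=z^2$.

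\begin{lemma}\label{lem:ls}
For a test form of rank $r$ and $0<\delta<1$, the number $F_{\le d}(\psi,\psi)$ can be computed with error at most $\delta z^2$ in $e^{cbL}(dr/\delta)^c$ operations.
\end{lemma}
\begin{proof}
Let $\Psi_k(x,y)=F_{\le k}(\Phi_k(x),\Phi_k(y))$, an element of $\C^{r_k}\otimes\F_k\otimes\F_k$. For row vectors $v$, define linear maps by
\[
\mathcal S_k(v\otimes\phi\otimes\phi')(x,y)=vF_k\bigl(\T_k\phi(x),\T_k\phi'(y)\bigr),\qquad
\Lambda_k(v\otimes\phi\otimes\phi')=vF_{>k}(R_k\phi,R_k\phi').
\]
Lemma~\ref{lem:core} gives $\Psi_k=\mathcal S_k\Psi_{k-1}$, $\Lambda_{k-1}=\Lambda_k\mathcal S_k$ and $\|\mathcal S_k\Xi\|\le e^{cb}\|\Xi\|_+$. The integral kernel of $\Lambda_k$ is bounded pointwise by $(z'_k)^2$, so \eqref{eq:z} and \eqref{eq:l1} give $\|\Lambda_k\|\le e^{cbL}z^2/z_k^2$.

Suppose that we know numbers $\hat z_k$ within a factor $e^{cb}$ of $z_k$. We solve the least-squares problem
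\begin{equation}\label{eq:ls}
\text{minimize}\quad\mathcal R=\sum_{k=1}^d\hat z_k^{-4}\,\|\Xi_k-\mathcal S_k\Xi_{k-1}\|^2\quad\text{over }\Xi_k\in\C^{r_k}\otimes\mathcal X_k\otimes\mathcal X_k,\quad\Xi_0=1,
\end{equation}
and output $\Xi_d\in\C$. The residuals are measured in the full spaces, without projection. By Lemma~\ref{lem:trial}, the admissible choice $\Xi_k=F_{\le k}(\Pi_k\Phi_k,\Pi_k\Phi_k)$ satisfies $\|\Xi_k-\Psi_k\|_+\le\eta e^{cbL}z_k^2$. The minimum is therefore at most $d\eta^2e^{cbL}$. Since $\Lambda_0\Xi_0=\Psi_d$ and $\Lambda_d$ is the identity, every minimizer satisfies
\[
|\Xi_d-\Psi_d|=\Bigl|\sum_{k=1}^d\Lambda_k(\Xi_k-\mathcal S_k\Xi_{k-1})\Bigr|\le e^{cbL}z^2\sqrt{d\,\mathcal R}\le d\eta\,e^{cbL}z^2 .
\]
We take $\eta=\delta e^{-cbL}/d$.

The numbers $\hat z_j$ are found for $j=1,\dots,d$ in turn. We run this procedure for $H_{\le j}$ with $F_i(A,B)=\tr AB$ and $\delta=1/2$, using $\hat z_{j-1}$ in place of $\hat z_j$, where $\hat z_0=1$. This is allowed by \eqref{eq:z}. Each run returns $z_j^2$ within a factor $2$, so errors do not accumulate.

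It remains to assemble \eqref{eq:ls}. We need the inner products among the basis functions of $\mathcal X_k$ and the matrix entries of $\T_k\phi$, for basis functions $\phi$ of $\mathcal X_{k-1}$. Each of these functions is an entry of a product
\[
G(0,\tau_1)X(\tau_1,Q_1)G(\tau_1,\tau_2)\cdots X(\tau_m,Q_m)G(\tau_m,b),
\]
where $G$ is the ordered exponential of $X(\tau,I)$. This is a continuous matrix product state \cite{VC}. Indeed, for the symmetrized product of $e_1,\dots,e_m$, take $X(\tau,I)=0$ and $X(\tau,Q)=\sum_le_l(\tau,Q)C_l$. Here $C_l$ is indexed by subsets of $\{1,\dots,m\}$, with entry $1$ at $(S,S\cup\{l\})$ for $l\notin S$ and zeros elsewhere. Applying $\T_k$ replaces $X$ by
\[
X'(\tau,Q)=\sum_a\bigl(X(\tau,W_a\otimes Q)+u_k(W_a\otimes Q)I\bigr)\otimes W_a .
\]
By the Dyson series, the inner product of two such functions, with matrices $X$ and $Y$, is an entry of the ordered exponential over $[0,b]$ of
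\[
\overline{X(\tau,I)}\otimes I+I\otimes Y(\tau,I)+\sum_{Q\in\mathcal Q_k}\mu_k(Q)^{-1}\,\overline{X(\tau,Q)}\otimes Y(\tau,Q).
\]
Retained multisets satisfy $2^m\le1/\eta$ and use only levels with $2^\ell\le\eta^{-16q}$. The ordered exponential is thus a product of at most $b\eta^{-16q}$ exponentials of matrices of size at most $(n/\eta)^2$. There are at most $(n^2d)^q$ strings in $\mathcal Q_k$, and \eqref{eq:ls} has at most $dr\,e^{cbL}\eta^{-c}$ unknowns. This proves the cost bound.
\end{proof}

The last step runs the TT-SVD algorithm \cite{Os} on Gram matrices, as in the tomography of matrix product states \cite{Cr}.

\begin{lemma}\label{lem:svd}
Under (W1)--(W3), the thermal problem can be solved at the cost \eqref{eq:cost}.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:ls} gives $\hat Z$. Put $\delta=\eps/\sqrt{24d}$, and let $r$ be the corresponding rank from Lemma~\ref{lem:trial}. Suppose that left-orthonormal cores of rank at most $r$ have been found for the sites $<k$. They define an isometry $U_{k-1}:\C^{r_{k-1}}\to\M^{\otimes(k-1)}$. Let $B$ be the $k$-th matricization of $\psi$, multiplied on the left by $(U_{k-1}\otimes I)^*$. It is within $\delta z$ of a matrix of rank at most $r$.

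Since $\psi$ is Hermitian, the entries of $BB^*$ are the numbers
\[
\tr\bigl[\tr_{\le k}(X\psi)\,\tr_{\le k}(Y^*\psi)\bigr],
\]
where $X,Y$ are columns of $U_{k-1}\otimes I$ and $\tr_{\le k}$ is the normalized partial trace. Each is the value of a test form of rank $r^2$. Its maps $F_i$ contract the two arguments with the cores of $X$ and $Y^*$ for $i\le k$, and take the trace of their product for $i>k$. The norm conditions follow from the Cauchy--Schwarz inequality, because the cores are left-orthonormal, and hence at every cut $X=\sum_aX_a'\otimes X_a''$ with orthonormal $X_a'$ and $\sum_a\|X_a''\|_2^2=1$. The same holds for $Y$.

By Lemma~\ref{lem:ls}, we can compute a Hermitian matrix within $\delta^2z^2/r$ of $BB^*$ in the spectral norm. Its $r$ leading eigenvectors, or all of them if there are fewer, form the next core. For $k=d$, the matrix $B$ is a single column and we keep one eigenvector. Each projection reduces the squared norm by at most $\delta^2z^2+2r\cdot\delta^2z^2/r=3\delta^2z^2$.

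The result is a TT operator $U$ with $\|U\|_2=1$ and $|\tr U^*\psi|^2\ge(1-3d\delta^2)z^2$. Up to a phase, $\|U-\psi/z\|_2\le\sqrt{6d}\,\delta$. The density matrix $\hat\rho=n^{-d}UU^*$ is then within $2\sqrt{6d}\,\delta=\eps$ of the Gibbs state in trace norm.
\end{proof}

In the two proofs below, we verify (W1)--(W3) after enlarging $\kappa$ to a suitable constant.

\subsubsection{Proof of Theorem \ref{thm:sum}}

\begin{proof}
Let $\mathcal Q_k$ and $\mathcal P_k$ index the non-zero rows and columns of $A_k$, and put
\[
\mu_k(Q)=\sum_P|A_k(Q,P)|^\theta,\qquad\nu_k(P)=\sum_Q|A_k(Q,P)|^\theta .
\]
Then (W1) holds and $\mu_k\le\kappa$. The sum $\sum_a(\mu_{k-1}+|u_k|^\theta)(W_a\otimes Q)$ equals $\mu_k(Q)$ for $Q\ne I$, and it is at most $\kappa$ for $Q=I$. As $|u_k|\le c|u_k|^\theta$, this gives (W3).

Let $p=\theta/(1-\theta)$. Since $|A_k(Q,P)|^{1-\theta}\le\mu_k(Q)^{1/p}$, we can write $\tilde A_k=\operatorname{diag}(\mu_k^{1/p})\,B$ with $|B(Q,P)|\le|A_k(Q,P)|^\theta/\sqrt{\mu_k(Q)\nu_k(P)}$. Schur's test gives $\|B\|\le1$. The singular values of $\tilde A_k$ are therefore dominated by the numbers $\mu_k(Q)^{1/p}$, which proves (W2). Lemma~\ref{lem:svd} applies.

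Now let $\alpha>2$. At most $cr^q$ terms have a support that begins at a given site $i$ and ends at $i+r$, $r\ge1$. Their coefficients have absolute sum at most $\kappa r^{-\alpha}$. By H\"older's inequality, the sum of their $\theta$-th powers is at most $cr^{-\alpha'}$, where $\alpha'=\alpha\theta-q(1-\theta)$. Choose $\theta$ so close to $1$ that $\alpha'>2$. A given site or cut lies in at most $r+1$ intervals $[i,i+r]$. Both sums in the theorem are thus bounded by $c+c\sum_r(r+1)r^{-\alpha'}<\infty$.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:svd}}

\begin{proof}
Let $\mathcal P_k$ and $\mathcal Q_k$ consist of all one-site strings. Put $\nu_k(P)=w(k+1-i)$ for $P$ at site $i$, and $\mu_k(Q)=w(j-k)$ for $Q$ at site $j$. Conditions (W1) and (W2) hold by assumption. Condition (W3) follows from the monotonicity of $w$, the bound $|J_P|\le\kappa w(j-i)$ and \eqref{eq:loc}. Lemma~\ref{lem:svd} applies.

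For $\alpha=2$, take $w(x)=1/x$ and $L=1+\log d$. With $x=j-k$ and $y=k+1-i$,
\[
|\tilde A_k(Q,P)|\le\frac{\kappa\sqrt{xy}}{(x+y-1)^2}\le\frac{\kappa}{x+y-1}.
\]
Hilbert's inequality gives $\sigma_1\le\pi n^2\kappa$. Summing the squares of the entries gives $\sum_j\sigma_j^2\le n^4\kappa^2\sum_{r\le d}1/r\le cL$. The hypotheses hold with $p=2$.
\end{proof}

\section{Sharpness of the Bounds}\label{sec:sharp}

In this section, we look at decay exponents below $2$. The answer is different for worst-case and for random couplings.

\subsection{Worst-Case Couplings}

\begin{theorem}\label{thm:hard}
For every $\alpha<2$ there are $\kappa$ and $\beta_0$ such that, for each fixed $\beta\ge\beta_0$, it is NP-hard to approximate $Z$ within a factor $2$ for classical two-body Ising chains with decay exponent $\alpha$.
\end{theorem}
\begin{proof}
Increasing $\alpha$ shrinks the class, so assume that $\alpha\in(1,2)$ is rational. We use Dyson's hierarchical model and a version of his argument for long-range order \cite{Dy}. Let $m_I\in[-1,1]$ be the average spin on an interval $I$. On a block of $2^h$ spins, take the energy $-\sum_I|I|^{2-\alpha}m_I^2$, summed over the dyadic subintervals of length at least $2$. Up to an additive constant, this is an Ising model with couplings of size at most $4|i-j|^{-\alpha}$.

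Let $f_h$ be the Gibbs expectation of $m^2$, where $m$ is the average over the whole block. Thus $f_0=1$. Put $a=\beta2^{(2-\alpha)h}\ge1$. The measure at level $h$ is obtained from two independent copies at level $h-1$ by reweighting with $e^{am^2}$. Convexity of $a\mapsto\log\E e^{am^2}$ gives $af_h\ge\log\E e^{am^2}$, with $\E$ referring to the independent copies. If $f_{h-1}\ge1/a$, then by symmetry and $m^2\le1$, each copy has average at least $(f_{h-1}-1/a)^{1/2}$ with probability at least $1/(2a)$. Hence
\[
f_h\ge f_{h-1}-\frac{1+2\log(2a)}{a},
\]
and this is trivial if $f_{h-1}<1/a$. For large $\beta_0$, the losses sum to at most $10^{-3}$. Each of the events $m\ge0.998$ and $m\le-0.998$ then has probability at least $1/4$, for every $h$.

Given a graph with $N$ vertices and edge set $\mathcal E\ne\emptyset$, place $N$ blocks of length $\ell=2^h$ side by side, so that $d=N\ell$. Add the energy $\ell^2d^{-\alpha}\sum_{uv\in\mathcal E}m_um_v$. The new couplings have size $d^{-\alpha}\le|i-j|^{-\alpha}$. Choose $\ell$ polynomial in $N$ such that $t:=\beta\ell^2d^{-\alpha}\ge1000N$. By multilinearity, the maximum of $-\sum m_um_v$ over $[-1,1]^N$ is $\Theta=2\operatorname{maxcut}-|\mathcal E|$. If $Z_0$ is the partition function without the added energy, then
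\[
t(\Theta-0.004|\mathcal E|)-N\log4\le\log(Z/Z_0)\le t\Theta .
\]
Approximating $Z$ and $Z_0$ within a factor $2$ thus determines $\Theta$ within $0.01|\mathcal E|$, even after rounding the couplings to polynomially many bits. Since $\operatorname{maxcut}\ge|\mathcal E|/2$, this determines the maximum cut within one percent. Approximating it within any fixed ratio above $16/17$ is NP-hard \cite{Has}.
\end{proof}

\subsection{Random Couplings}

Singular values detect cancellations that sums of absolute values miss. We illustrate this with a quantum version of the power-law spin glass of \cite{KAS}.

\begin{corollary}
Let $n=q=2$ and $\alpha>3/2$. For Pauli strings with support $\{i,j\}$, let $J_P=\xi_P|i-j|^{-\alpha}$ with independent centered $\xi_P\in[-1,1]$. Allow arbitrary bounded one-site terms. With probability at least $1-1/d$, the thermal problem is solved for all $\beta$ and $\eps$ in $d^{c(1+\beta)}\eps^{-c}$ operations.
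\end{corollary}
\begin{proof}
Choose $\gamma>1$ and $p\ge1$ with $\gamma+1/p+1/2<\alpha$. Put $R=\lceil\log d\rceil$ and $w(x)=\min(1,(R/x)^\gamma)$, so that we may take $L=cR$. With $x=j-k$ and $y=k+1-i$, split $\tilde A_k$ according to the size of $\max(x,y)$.

The part with $\max(x,y)\le R$ has bounded row and column sums and rank at most $3R$. For $X=2^\ell R$, $\ell\ge1$, the part with $X/2<\max(x,y)\le X$ has size at most $3X$ and independent centered entries bounded by $c2^{\ell\gamma}X^{-\alpha}$. An $N\times N$ matrix with independent centered entries in $[-1,1]$ has norm at most $c(\sqrt N+t)$ with probability at least $1-2e^{-t^2}$ \cite[Theorem 4.4.5]{Ve}. Take $t^2=4X\ge4\log d$ and a union bound over the at most $d^2$ pairs $(k,\ell)$. With probability at least $1-1/d$, each of these parts has Schatten $p$-norm at most $c2^{\ell(\gamma+1/p+1/2-\alpha)}$. These bounds are summable, so $\sigma_1\le c$ and $\sum_j\sigma_j^p\le cR$. Theorem~\ref{thm:svd} applies.
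\end{proof}

\section{Gapped Ground States}\label{sec:gs}

A spectral gap does not control the number of low-lying states, so the Gibbs state at $\beta=O(\log d)$ need not be close to the ground state. We give a separate argument. It follows the scheme of Landau, Vazirani and Vidick \cite{LVV}, with a net of constant size as in \cite{Hu}. Their error reduction step is replaced by a truncated Dyson expansion across the cut. In this section, $c$ may also depend on the gap $\Delta$.

\begin{theorem}\label{thm:gs}
Let $H$ have decay exponent $\alpha>2$, a unique normalized ground state $g$ and a spectral gap of at least $\Delta$. Then a TT vector within $\eps$ of $g$, up to a phase, can be computed deterministically in $(d/\eps)^c$ operations.
\end{theorem}

We use two known facts under these hypotheses. The entanglement entropy of $g$ across every cut is at most $c$ \cite{KS}. For $0<\delta<1$, some TT vector of rank at most $(d/\delta)^c$ is within $\delta$ of $g$ \cite{Kim}. Note also that $\sum_{P,Q}|A_k(Q,P)|\le c$. The next lemma follows the analysis of time evolution in \cite{Kim}.

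\begin{lemma}\label{lem:time}
Given a TT vector $v$ of rank $r$ and norm at most $1$, the vector $e^{-itH}v$ can be computed in the TT format with error $\delta$ in $e^{c|t|}(dr/\delta)^c$ operations. No gap is needed.
\end{lemma}
\begin{proof}
Alternate Euler steps $I-ihH$, $|h|\le d^{-2}$, with SVD truncations to rank $D$ at each cut in turn. A truncation can be realized by a projection on either side of its cut. It therefore increases neither the rank nor the nuclear norm of any matricization. The identity
\[
I-ihH=(I-ihH_{\le k})\otimes(I-ihH_{>k})+h^2H_{\le k}\otimes H_{>k}-ihV_k
\]
shows that an Euler step multiplies each nuclear norm by at most $1+c|h|$. These norms stay below $\sqrt r\,e^{c|t|}$, so each truncation has error at most $\sqrt{r/D}\,e^{c|t|}$. The total error is at most $e^{c|t|}|t|\,(c|h|d^2+d|h|^{-1}\sqrt{r/D})$. Choose $h$ and then $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gs}]
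Let $E_0$ be the ground energy and $\eps_0>0$ a small constant. By the entropy bound, there is a constant integer $B$ such that, at every cut, the squared Schmidt coefficients of $g$ below $1/B$ sum to at most $\eps_0^2$. For $k=0,\dots,d$ we construct a list $\mathcal V_k$ of boundedly many TT vectors on the first $k$ sites, of norm at most $1$ and rank at most $D=d^c$, such that
\begin{equation}\label{eq:inv}
|\langle v\otimes w,g\rangle|\ge1/(2B)\quad\text{for some }v\in\mathcal V_k\text{ and some unit vector }w.
\end{equation}
We start with $\mathcal V_0=\{1\}$ and suppose that $\mathcal V_{k-1}$ is given.

Discarding the small Schmidt coefficients at cut $k$ gives $g'=(I\otimes U)\gamma$, where $U$ is an isometry defined on $\C^{B'}$, $B'\le B$, and $\gamma=(I\otimes U^*)g$. The vectors $g'$ and $g-g'$ have orthogonal supports on both sides of the cut. Hence
\begin{equation}\label{eq:energy}
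\langle g',(H-E_0)g'\rangle=-\langle g',V_k(g-g')\rangle\le c\eps_0.
\end{equation}
Let $K$ and $K'$ be $H_{\le k}$ and $H_{>k}$ minus their smallest eigenvalues. Comparison with a product of their ground states gives $\langle g,(K+K')g\rangle\le2\|V_k\|$. Therefore $\langle\gamma,K\gamma\rangle\le c$ and $\|U^*K'U\|\le cB$.

\emph{Step 1: enlargement.} Using Lemma~\ref{lem:time}, compute to accuracy $d^{-c}$ all vectors
\begin{equation}\label{eq:dyson}
e^{-it_0H_{\le k}}P_1e^{-it_1H_{\le k}}\cdots P_me^{-it_mH_{\le k}}(v\otimes e_a).
\end{equation}
Here $m\le c$, $v\in\mathcal V_{k-1}$, $e_a$ is a standard basis vector of $\C^n$, the $P_l$ are left strings of $V_k$, and the $t_l$ lie on a grid of mesh $d^{-c}$ in $[-c\log d,c\log d]$. Their span $S$ has polynomial dimension. We claim that for any fixed $\delta>0$ the constants can be chosen so that some $\tilde\gamma\in S\otimes\C^{B'}$ satisfies
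\begin{equation}\label{eq:wit}
\|\tilde\gamma-\gamma\|\le\delta,\qquad\|K^{1/2}\tilde\gamma\|\le\|K^{1/2}\gamma\|+\delta.
\end{equation}

By \eqref{eq:inv}, some $\phi=v\otimes e_a\otimes w$ with $\|w\|=1$ has overlap at least $1/(2Bn)$ with $g$. Given $\delta_1>0$, the vector $e^{-s(H-E_0)^2}\phi/\langle g,\phi\rangle$ is within $\delta_1$ of $g$ for a large constant $s$. Write the filter as a Gaussian integral of $e^{-it(H-E_0)}$. Cut off the integral at a constant time, and the Dyson series in $V_k$ at a constant order. This gives a vector $g_1$ within $2\delta_1$ of $g$. It is an integral, of bounded total weight, of product vectors with left factors of the form \eqref{eq:dyson}.

The same is true of $\gamma_1=(e^{-K^2/T^2}\otimes U^*)g_1$, since the new filter only averages over $t_0$. From $(1-e^{-x^2})^2\le x$ and $\sqrt x\,e^{-x^2}\le1$ for $x\ge0$, we get
\[
\|\gamma_1-\gamma\|\le2\delta_1+c/\sqrt T,\qquad\|K^{1/2}\gamma_1\|\le\|K^{1/2}\gamma\|+2\delta_1\sqrt T.
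\]
Choose $T$ large and then $\delta_1$ small. Cutting off the Gaussian tail, rounding the times and inserting the computed vectors changes $\gamma_1$ by at most $\delta_1/d$. As $\|K\|\le cd$, this proves \eqref{eq:wit}.

\emph{Step 2: reducing the dimension.} Choose a constant $r_0$ such that the terms of $V_k$ of diameter above $r_0$ have total norm at most $\eps_0$. Let $V'$ be the sum of the other terms. For a density matrix $\varrho$ on the first $k$ sites and $\C^{B'}$, let $Y(\varrho)$ be its marginal on the last $\min(r_0,k)$ sites and $\C^{B'}$. Put $\delta_2=\eps_0/B$. For each $B'\le B$, take a $\delta_2$-net of constant size for such marginals in trace norm. For each net point $Y$, minimize $\Tr(H_{\le k}\varrho)$ over density matrices on $S\otimes\C^{B'}$ with $\Tr|Y(\varrho)-Y|\le2\delta_2$. This is a semidefinite program of polynomial size. We solve it with tolerance $\delta_2$ in the objective and in the last constraint.

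Consider the correct $B'$ and the net point closest to the marginal of $\gamma/\|\gamma\|$. If $\delta$ is small, then $\tilde\gamma/\|\tilde\gamma\|$ is feasible. For the computed $\varrho$, the expectation of $K$ thus exceeds its value in $\gamma/\|\gamma\|$ by at most $c\eps_0$, and the two marginals differ by at most $4\delta_2$. The operator $U^*(K'+V')U$ has norm at most $cB$, and its expectation depends only on this marginal. By \eqref{eq:energy}, the state $U\varrho U^*$ has energy at most $E_0+c\eps_0$, where $c$ does not depend on $\eps_0$ or $B$.

Fix $\eps_0$ so that $c\eps_0\le\Delta/100$. Then $\langle\gamma,\varrho\gamma\rangle\ge0.99$. The leading eigenvector $\sum_jv_j\otimes e_j$ of $\varrho$ therefore has squared overlap at least $0.98$ with $\gamma$, and $|\langle v_j\otimes Ue_j,g\rangle|\ge0.9/B$ for some $j$. We collect the vectors $v_j$ from all the programs.

\emph{Step 3: reducing the ranks.} Truncate each collected vector to rank $D$ at every cut in turn, and call the resulting list $\mathcal V_k$. Each truncation removes a part whose matricization has spectral norm at most $D^{-1/2}$. Let $\hat g$ be a TT vector of rank $D_0=d^c$ within $0.1/B$ of $g$. After contraction with $Ue_j$, its matricizations have nuclear norm at most $2\sqrt{D_0}$. The overlap with $g$ thus changes by at most $2d\sqrt{D_0/D}+0.2/B$. The choice $D=100B^2d^2D_0$ gives \eqref{eq:inv}. The list size and $D$ do not depend on $k$, so the total cost is polynomial.

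Finally, some $v\in\mathcal V_d$ has overlap at least $1/(2B)$ with $g$. Compute $e^{-itH}v$ to accuracy $(\eps/d)^c$ for all $v\in\mathcal V_d$ and all $|t|\le c\log(d/\eps)$ on a grid of mesh $(\eps/d)^c$. The filter $e^{-s(H-E_0)^2}$ with $s=c\log(d/\eps)$ shows that their span contains a unit vector of energy at most $E_0+\Delta\eps^2/2$. The unit vector of least energy in this span is then within $\eps$ of $g$, up to a phase.
\end{proof}

\section{Conclusions}\label{sec:end}

We have shown that thermal states and gapped ground states of quantum spin chains with decay exponent $\alpha>2$ can be computed in polynomial time. For two-body interactions, the thermal problem is polynomial at every fixed temperature if $\alpha\ge2$, and NP-hard at low temperature if $\alpha<2$. The phase transition at $\alpha=2$ is therefore not a computational obstacle.

The exponents in our bounds are large, and we have not tested the algorithms numerically. Three cases are not covered: general many-body interactions at $\alpha=2$, ground states for $\alpha\le2$, and exact power laws $|i-j|^{-\alpha}$ with $1<\alpha<2$. In the last case the singular values of the subdiagonal blocks decay quickly, as in the setting of \cite{RDGS}, but the leading ones are too large for the comparison \eqref{eq:z}.

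\end{document}
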